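\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The BBP transition for exclusion processes\\ with arbitrary monotone jump rates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study totally asymmetric exclusion processes with step initial condition in which the jump rate is an arbitrary bounded nondecreasing function of the gap, and finitely many particles are slower than the rest. For $q$-TASEP, Barraquand \cite{Bar} proved that the position of a particle undergoes the Baik--Ben Arous--P\'ech\'e transition. We prove that this transition is universal. Neither the rates nor the hydrodynamic flux need be concave. The Tracy--Widom phase requires no further condition on the rates. The two other phases require a tail condition, which cannot be dropped.
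\end{abstract}
\noindent\textbf{\textit{Keywords---}} Zero-range process, KPZ universality, Tracy--Widom distribution, phase transition.

\section{Introduction and main result}

Consider particles on $\Z$ which jump one step to the right, the $n$-th one at rate $a_n\,g(\text{gap})$, where the gap counts the empty sites in front of it. The choice $g(j)=\mathbf 1_{j\geq1}$ gives TASEP, and $g(j)=1-q^j$ gives the $q$-TASEP of \cite{BC}. With step initial condition and equal speeds, both have GUE Tracy--Widom fluctuations \cite{Joh,FV}. A few slower particles produce the transition that Baik, Ben Arous and P\'ech\'e found for spiked random matrices. This was shown for TASEP in \cite{BBP,Baik}, for $q$-TASEP in \cite{Bar}, and for other solvable models in \cite{AB,Vet}. All these proofs start from exact formulas.

KPZ universality predicts that $g$ only affects the scaling constants. The gaps form a zero-range process, whose hydrodynamic limit is known for nondecreasing $g$ \cite{Rez}. Bal\'azs, Komj\'athy and Sepp\"al\"ainen \cite{BKS} proved that the stationary current fluctuates on the scale $t^{1/3}$ when $g$ is concave with geometrically decreasing increments. Fluctuation bounds for other non-solvable models with product invariant measures are in \cite{LNS,Gen}. Under weak asymmetry, stationary systems of this kind converge to the stochastic Burgers equation \cite{GJ,GP}. We know of no published Tracy--Widom theorem for a fixed non-solvable $g$.

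We prove the transition for general nondecreasing $g$. The proof has two main steps, and both come from a self-duality of second class particles. The first shows that an artificial viscosity hardly changes the stationary process, even when it is large enough to put the system in the weakly asymmetric regime. Universality at fixed asymmetry then follows from the theory of energy solutions. Comparing dynamics through the Dirichlet form of a common invariant measure is an idea of Quastel and Sarkar \cite{QS}. The second step bounds the mean height in a rarefaction fan to precision $t^{1/3}$. It does the work of the microscopic concavity of \cite{BKS}, using only a property of the macroscopic flux. Monotonicity then carries the result to the step initial condition, in the spirit of \cite{ACH}. The theorem of \cite{Bar} is used at the end, to name the limit.

\subsection{The model}

Throughout, $g:\Z_{\geq0}\to[0,1]$ is nondecreasing, with $g(0)=0<g(1)$ and $g(\infty)=\lim_j g(j)=1$. The particles start from $X_n(0)=-n$, $n\geq1$, and $X_n$ increases by one at rate $a_n\,g(X_{n-1}-X_n-1)$, with $X_0=+\infty$. The speeds $a_n$ are positive, and all but finitely many equal $1$. We set $\alpha=\min_n a_n$. If $\alpha<1$, we let $k$ be the number of particles of speed $\alpha$.

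\begin{defi}
For $z\in[0,1)$, let $\pi_z$ be the probability measure on $\Z_{\geq0}$ proportional to $z^j/(g(1)\cdots g(j))$, and let $\rho(z)$ be its mean. For $z\geq1$ we set $\rho(z)=+\infty$.
\end{defi}

The function $\rho$ is analytic on $[0,1)$ and tends to infinity at $1$. Independent gaps with law $\pi_z$ are stationary, and the particles then move at velocity $z$. Hydrodynamics suggests that
\[
\frac{X_N(\kappa N)+N}{N}\longrightarrow\max_{0\leq z\leq\alpha}\big(\kappa z-\rho(z)\big).
\]
For $q$-TASEP, $\rho$ is strictly convex. In general it is not, and the profile may contain shocks even without slow particles. For instance, if $g(1)=1/3$ and $g(2)=1$, then $\rho(z)=\frac z{1-z}+\frac{2z}{1+2z}$ is concave near $0$.

\subsection{Main result}

\begin{defi}[Distribution functions]
For $k\geq0$ and $b\in\R$, let $F_{k,b}(x)=\det(I-K_{k,b})_{L^2(x,\infty)}$, where
\[
K_{k,b}(u,v)=\frac1{(2i\pi)^2}\int_{e^{-2i\pi/3}\infty}^{e^{2i\pi/3}\infty}\!\dd w\int_{e^{-i\pi/3}\infty}^{e^{i\pi/3}\infty}\!\dd z\;\frac{e^{z^3/3-zu}}{e^{w^3/3-wv}}\,\frac1{z-w}\Big(\frac{z-b}{w-b}\Big)^k .
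\]
The contours are disjoint and that of $w$ passes to the right of $b$. For $k=0$ this is the Tracy--Widom distribution $F_{\rm GUE}$, and for $k\geq1$ it is the BBP distribution of rank $k$. Let $G_k$ be the distribution function of the largest eigenvalue of a $k\times k$ Hermitian matrix with density proportional to $e^{-\operatorname{tr}M^2/2}$.
\end{defi}

When $\rho''(\lambda)>0$, the scales of position and time at $\lambda$ are
\begin{equation}\label{scales}
\sigma=\big(\lambda^2\rho''(\lambda)N/2\big)^{1/3},\qquad L=2\sigma^2/\lambda .
\end{equation}
For $y\in\R$, we define $\xi_N$ by
\[
X_N(t)+N=\lambda t-\rho(\lambda)N+\sigma y^2-\sigma\xi_N,\qquad t=\kappa N+Ly .
\]
When the slow particles influence the limit, we will assume that
\begin{equation}\label{tail}
1-g(j)=o(1/j).
\end{equation}

\begin{theorem}\label{main}
Let $\kappa>0$ be such that $z\mapsto\kappa z-\rho(z)$ has a unique maximizer $\lambda$ on $[0,\alpha]$, with $\lambda>0$.
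\begin{itemize}
\item If $\lambda<\alpha$ and $\rho''(\lambda)>0$, then for all $x,y\in\R$,
\[
\lim_{N\to\infty}\PP(\xi_N<x)=F_{\rm GUE}(x).
\]
\item If $\lambda=\alpha$, $\rho'(\alpha)=\kappa$, $\rho''(\alpha)>0$ and \eqref{tail} holds, then for all $x,y\in\R$,
\[
\lim_{N\to\infty}\PP(\xi_N<x)=F_{k,y}(x).
\]
\item If $\lambda=\alpha$, $\rho'(\alpha)<\kappa$ and \eqref{tail} holds, then for $t=\kappa N+O(N^{2/3})$ and all $x\in\R$,
\[
\lim_{N\to\infty}\PP\left(\frac{\alpha t-\rho(\alpha)N-(X_N(t)+N)}{\sqrt{\alpha(\kappa-\rho'(\alpha))N}}<x\right)=G_k(x).
\]
\end{itemize}
\end{theorem}

\begin{rem}\label{qcase}
For $g(j)=1-q^j$ this statement is \cite[Theorem 1]{Bar}, whose first two cases we use in this form. In the notation of that paper, $\lambda=q^\theta$, $f=\lambda\kappa-\rho(\lambda)$, $\chi=|\log q|^3\lambda^2\rho''(\lambda)/2$ and $y=c(\log q)^2/(2\chi^{2/3})$.
\end{rem}

\begin{rem}
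The maximum is positive exactly when $\kappa>\inf_{0<z\leq\alpha}\rho(z)/z$. All such $\kappa$ outside a locally finite set fall under one of the three cases. Indeed, the maximizers increase with $\kappa$, two positive maximizers for the same $\kappa$ enclose a zero of $\rho''$, and these zeros are isolated. The excluded directions are shocks and points where $\rho''(\lambda)=0$. We prove nothing about them.
\end{rem}

\begin{rem}
Condition \eqref{tail} cannot be weakened to $O(1/j)$, see Remark \ref{sharp}.
\end{rem}

\section{Asymptotic analysis}

We view the gaps as queues in series. An \emph{input} is a right-continuous nondecreasing function $A$ on $\R$ which moves by unit jumps, the arrivals. Queue $n\geq1$ has length $\eta_n$ and carries a rate one Poisson clock with marks uniform on $(0,1)$. At a ring with mark $U\leq g(\eta_n)$, it passes a customer to queue $n+1$. We set $A_0=A$ and $A_n=A_{n-1}-\eta_n$. Our inputs are independent of the clocks. Near $-\infty$ they are constant or Poisson with rate less than $1$, and the queues start empty in the remote past.

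Fix $n_0$ such that $a_n=1$ for $n>n_0$ and $\min_{n\leq n_0}a_n=\alpha$. For the input
\begin{equation}\label{trueinput}
A(t)=X_{n_0}(t)+n_0\quad(t\geq0),\qquad A(t)=0\quad(t\leq0),
\end{equation}
we have $A_{N-n_0}=X_N+N$. We use three classical facts. In the first two, the inputs share the same clocks.
\begin{itemize}
\item[(M1)] If $A\leq B+c$, then $A_n\leq B_n+c$ for all $n$.
\item[(M2)] If $B-A$ is nondecreasing, then $B_n(t)-A_n(t)$ is nondecreasing in $t$ and nonincreasing in $n$.
\item[(B)] For a Poisson input of rate $\lambda<1$, the $\eta_n(t)$ are independent with law $\pi_\lambda$ for each $t$, and every $A_n$ has Poisson increments of rate $\lambda$. Under time reversal, the first $n$ queues form the same system in the opposite order (Burke's theorem, see \cite{Kel}).
\end{itemize}

Given all trajectories, we place \emph{arrows} at each queue $n$ according to independent Poisson processes of intensity $g(\eta_n(t)+1)-g(\eta_n(t))$. A \emph{tracer} moves to the next queue whenever it meets an arrow. It is a second class particle: the system together with a tracer evolves as a system with one more customer. Let $T_n(s)$ be the time at which the tracer entering at time $s$ leaves queue $n$. Following the same arrows backwards in time from queue $n$ at time $t$, we leave queue $1$ at a time $S_n(t)$. By (B), in the stationary case this backward path is a tracer of the reversed system. The self-duality is
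\begin{equation}\label{dual}
T_n(s)<t\iff s<S_n(t).
\end{equation}
Both sides say that $(s,t)$ contains an increasing sequence of arrows at queues $1,\dots,n$. Note that $S_n(t)$ is nondecreasing in $t$ and nonincreasing in $n$.

The case $f=1$ of the next lemma is a version of an identity of Ferrari and Kipnis \cite{FK}.

\begin{lem}\label{palm}
Let the input be Poisson with a bounded intensity $\mu(s)$ which vanishes near $-\infty$. Write $\eta_i=\eta_i(t)$, and let $\mathcal O$ be the set of departure times from queue $n$ before $t$. For bounded $f$,
\[
\EE\big[g(\eta_n)f(\eta_1,\dots,\eta_{n-1},\eta_n-1,\mathcal O)\big]=\EE\big[\mu(S_n(t))f(\eta_1,\dots,\eta_n,\mathcal O)\big].
\]
\end{lem}

\begin{proof}
Suppose first that $\mu$ equals a constant $\lambda\in(0,1)$ near $-\infty$. Up to time $t$, the system has a density with respect to the stationary one, proportional to the product of $\mu(s)/\lambda$ over the arrivals $s$. In the stationary system, the past is obtained by running the reversed queues from $(\eta_1,\dots,\eta_n)$ with input $\mathcal O$. Since $g(j+1)\pi_\lambda(j+1)=\lambda\pi_\lambda(j)$, the left-hand side is $\lambda$ times the stationary expectation of $f$ times the density, the latter being computed with one more customer in queue $n$. This customer follows the arrows backwards and creates one more arrival, at $S_n(t)$. It multiplies the density by $\mu(S_n(t))/\lambda$, which gives the formula.

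In general, replace $\mu$ by $\lambda$ on $(-\infty,-R)$ and let $R\to\infty$. With probability tending to one, the first $n$ queues are empty at time $-R/2$, and $S_n(t)>-R/2$ because $g(1)>0$.
\end{proof}

When $\rho''(\lambda)>0$ and $\kappa=\rho'(\lambda)$, we rescale by
\[
\hat A_n(x)=\sigma^{-1}\big(A_n(\kappa n+Lx)-\lambda(\kappa n+Lx)+\rho(\lambda)n\big),\qquad\hat A=\hat A_0 .
\]
Here $\sigma$ and $L$ are always those of \eqref{scales}, whatever $n$ is. A Poisson input has \emph{slope} $m$ if its rate is $\lambda+m\sigma/L$. If $A(0)=0$, then $\hat A$ converges to a Brownian motion with variance $2$ and drift $m$. A sequence of processes is called \emph{tight} if it is tight for locally uniform convergence, with continuous limit points.

\subsection{Stationary inputs}

\begin{prop}\label{stat}
Let $\lambda\in(0,1)$, $\kappa=\rho'(\lambda)$, and let $A$ be a Poisson input with $A(0)=0$.
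\begin{enumerate}
\item If $A$ has rate $\lambda$, then $N^{-1/3}\big(A_N(\kappa N)-(\lambda\kappa-\rho(\lambda))N\big)$ is bounded in probability.
\item If $\rho''(\lambda)>0$ and $A$ has slope $m$, then $(\hat A,\hat A_N)$ converges in law, locally uniformly, to a continuous limit which depends neither on $g$ nor on $\lambda$. The limit law of $\hat A_N(m/2)-m^2/4$ does not depend on $m$.
\end{enumerate}
\end{prop}

For the proof we add viscosity. Let $\omega_0$ be a Poisson point process of rate $\lambda$. To obtain $\omega_n$ from $\omega_{n-1}$, pass its points through a queue, translate the departure times by $-\kappa$, and let them perform independent Brownian motions for a duration $\nu$. This Markov chain is stationary, and $\nu=0$ gives the original system.

We use standard facts on the Poisson space, for which see \cite{LP}. Write $\langle f,\omega\rangle=\sum_{s\in\omega}f(s)$ and $D_su(\omega)=u(\omega+\delta_s)-u(\omega)$. The Brownian stage has a self-adjoint semigroup $P_\nu=e^{-\nu\mathsf H}$. On each chaos, $\mathsf H$ is the Fourier multiplier $|p|^2/2$, and
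\[
\EE[u\,\mathsf Hv]=\frac\lambda2\int\EE[\partial_sD_su\;\partial_sD_sv]\dd s .
\]

\begin{lem}\label{visc}
For real $f_0,f_1\in C_c^\infty(\R)$, let $\mathcal Z(\nu)=\EE\big[e^{i\langle f_0,\omega_0\rangle+i\langle f_1,\omega_N\rangle}\big]$. Then
\[
|\mathcal Z(\nu)-\mathcal Z(0)|\leq\lambda\|f_0'\|_1\|f_1\|_\infty\sqrt{2N\nu}.
\]
\end{lem}

\begin{proof}
Put $U=e^{i\langle f_0,\omega_0\rangle}$ and $V=e^{i\langle f_1,\omega_N\rangle}$. Let $\tilde\omega_n$ be the configuration in the middle of the $n$-th Brownian stage, and let $u_n,v_n$ be the conditional expectations of $U,V$ given $\tilde\omega_n$. The semigroup $P_\nu$ is strongly continuous, and differentiable in norm for $\nu>0$. Hence $\mathcal Z$ is continuous, and for $\nu>0$,
\begin{equation}\label{Zprime}
\mathcal Z'(\nu)=-\frac\lambda2\sum_{n=1}^N\int\EE[\partial_sD_su_n\;\partial_sD_sv_n]\dd s .
\end{equation}

We extend the tracers to this chain. After each queue they are translated by $-\kappa$, and during the $n$-th Brownian stage they are all moved by one additional Brownian motion $\beta_n$. Backward tracers undo these moves. A tracer still describes an added point, in either direction, and \eqref{dual} still holds. For the tracer started from $r$, let $Y_n(r)$ be its position in the middle of the $n$-th stage and $T(r)$ its final position.

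Adding a point $s$ to $\tilde\omega_n$ multiplies $U$ by $e^{if_0(S)}$, where $S$ is the end of the backward tracer from $s$. By \eqref{dual},
\[
D_su_n=\EE\Big[U\int(e^{if_0})'(r)\,\mathbf 1_{Y_n(r)<s}\dd r\;\Big|\;\tilde\omega_n\Big].
\]
The $n$-th integral in \eqref{Zprime} is therefore $\int(e^{if_0})'(r)\,\EE\big[U\,\partial_sD_sv_n(\tilde\omega_n)|_{s=Y_n(r)}\big]\dd r$.

Likewise, $D_sv_n$ is the conditional expectation of $V(e^{if_1(T)}-1)$ for a tracer placed at $s$. This tracer is first moved by $\zeta_n=\beta_n(\nu)-\beta_n(\nu/2)$. By Gaussian integration by parts, differentiating in $s$ amounts to inserting the factor $2\zeta_n/\nu$. The Markov property now gives
\[
\mathcal Z'(\nu)=-\frac\lambda\nu\int(e^{if_0})'(r)\,\EE\Big[UV\big(e^{if_1(T(r))}-1\big)\sum_{n=1}^N\zeta_n\Big]\dd r .
\]
Since $\EE|\sum\zeta_n|\leq\sqrt{N\nu/2}$, the lemma follows by integrating in $\nu$.
\end{proof}

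In the next lemma, $\lambda$ may depend on $N$ and converge in $(0,1)$, and $L$ is any sequence such that $L/N^{2/3}$ has a positive limit. Fix $\eps>0$ and set
\[
\nu=\eps L^2/N,\qquad\gamma=\lim_{N\to\infty}\frac{N\sqrt\lambda\,\rho''(\lambda)}{2L^{3/2}} .
\]
We run the chain in continuous time $\tau\geq0$. The queue acts just after time $n/N$, and the Brownian stage fills $(n/N,(n+1)/N]$. For a Schwartz function $\varphi$, let
\[
\Y_\tau(\varphi)=(\lambda L)^{-1/2}\Big(\langle\varphi(\cdot/L),\omega(\tau)\rangle-\lambda L\int\varphi\Big).
\]
Let $j_\delta=\delta^{-1}j(\cdot/\delta)$, where $j$ is a smooth, even, compactly supported probability density. We need the uniqueness of energy solutions.

\begin{theorem}[{Gubinelli--Perkowski \cite[Section 2]{GP}}]\label{GP}
Let $(\Y,\A)$ be continuous processes with values in $\mathcal S'(\R)$, with $\A_0=0$, such that each $\Y_\tau$ is a standard white noise and, for every Schwartz function $\varphi$:
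\begin{enumerate}
\item $\A(\varphi)$ has zero quadratic variation, and $\Y_\tau(\varphi)-\Y_0(\varphi)-\frac\eps2\int_0^\tau\Y(\varphi'')-\A_\tau(\varphi)$ is a martingale in the filtration of $(\Y,\A)$, with bracket $\eps\tau\|\varphi'\|_2^2$;
\item for every $T$, the same holds for $(\Y_{T-\tau},\A_{T-\tau}-\A_T)_{\tau\leq T}$;
\item $\A_\tau(\varphi)=\lim_{\delta\to0}\gamma\int_0^\tau\int_\R\varphi'\,(\Y*j_\delta)^2$ in $L^2$.
\end{enumerate}
Then the law of $\Y$ is determined by $\eps$ and $\gamma$.
\end{theorem}

\begin{lem}\label{weak}
The pair $(\Y_0,\Y_1)$ converges in law to a limit which depends only on $\eps$ and $\gamma$. Moreover $\EE|\Y_1(\varphi)-\Y_0(\varphi)|^2\leq C_\eps(\|\varphi'\|_2^2+\|\varphi''\|_2^2)$, uniformly in $N$ and $\varphi$.
\end{lem}

\begin{proof}
We follow the scheme of \cite{GJ}. Constants may depend on $\eps$.

\emph{Step 1: the current.} Let $Q$ be the length of a stationary queue with arrivals $\omega$, and let $J(s)=Q(s+\kappa)-\omega((s,s+\kappa])$. The queue and the translation change $\langle f,\omega\rangle$ by $\int f'J$. With $\psi=\lambda^{-1/2}L^{-3/2}\varphi'(\cdot/L)$, It\^o's formula gives
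\begin{equation}\label{ito}
\Y_\tau(\varphi)=\Y_0(\varphi)+\frac\eps2\int_0^\tau\Y(\varphi'')+M_\tau+\A_\tau,\qquad\A_\tau=\sum_{0\leq n<\tau N}\int\psi J_n .
\end{equation}
Here $M$ is a continuous martingale. Its bracket has mean $\eps\tau\|\varphi'\|_2^2$ and converges to this value in $L^2$. The Brownian stages are reversible, so the same decomposition holds backwards in time.

The time the queue needs to empty has exponential tails, also when up to three customers are added. Hence the correlations of $J$ decay exponentially and $\EE(\int\psi J)^2\leq C\|\psi\|_2^2$. An added customer has no effect once the queue has emptied, so $F=\EE[J(0)\mid\omega]$ satisfies
\begin{equation}\label{decay}
\|D_{s_1}\cdots D_{s_l}F\|_2\leq Ce^{-c\max_i|s_i|},\qquad l\leq3 .
\end{equation}
The chaos kernels of $F$ are $F_l=\EE[D^lF]/l!$. Their integrals are the Taylor coefficients at $\lambda$ of $\rho(z)-\kappa z$, the mean of $J$ at arrival rate $z$. Thus $\int F_1=0$ and $\int F_2=\rho''(\lambda)/2$.

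\emph{Step 2: replacement by a square.} For $\ell\geq1$, with $I_2$ the double Wiener--It\^o integral, define
\[
F_\psi=\int\psi(s)F(\omega-s)\dd s,\qquad\mathcal Q=\int\psi(s)\,I_2\big(j_\ell(\cdot-s)^{\otimes2}\big)\dd s,\qquad R=F_\psi-\tfrac12\rho''(\lambda)\mathcal Q .
\]
We have $\|\mathcal Q\|_2^2\leq C\|\psi\|_2^2/\ell$ and $\|R\|_2^2\leq C\|\psi\|_2^2$. Let $E_r$ be the projection on the frequencies $|p|\leq r$. We claim that
\begin{equation}\label{spec}
\|E_rR\|_2^2\leq C\|\psi\|_2^2\big(r^2+r\min(1,\ell r)^2\big),\qquad r\leq1 .
\end{equation}
By Step 1, the first two kernels of $R$ have Fourier transforms $\hat\psi(p)\,O(|p|)$ and $\hat\psi(p_1+p_2)\,O(\min(1,\ell|p|))$, so they obey \eqref{spec}. The other chaoses together contribute at most
\[
C\int_{|p_1|,|p_2|\leq r}\big\|\widehat{D^3F_\psi}(p_1,p_2,p_3)\big\|_2^2\dd p,
\]
where
\[
\widehat{D^3F_\psi}(p)=\int_{\R^3}\!\dd u\,e^{-ip\cdot u}\int\psi(s)\,e^{-is(p_1+p_2+p_3)}(D^3_uF)(\omega-s)\dd s .
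\]
Minkowski's inequality in $u$ and Plancherel's theorem in $p_3$ bound this contribution by $Cr^2\|\psi\|_2^2(\int\|D_u^3F\|_2\dd u)^2$. With \eqref{decay}, this proves \eqref{spec}.

Next comes the usual resolvent bound (see \cite{KLO}). The transition operator of $(\omega_n)$ is $\mathcal P=KP_\nu$ with $K$ a contraction, so $\langle u,\mathcal Pu\rangle\leq\frac12\langle u,(1+P_{2\nu})u\rangle$. For $1\leq n\leq N$, solve $(1+\frac1n-\mathcal P)u=R$ and let $\mathsf B=\frac1n+\frac12(1-P_{2\nu})$. Then $\langle u,\mathsf Bu\rangle\leq\langle u,R\rangle$, and the Cauchy--Schwarz inequality gives $\langle u,R\rangle\leq\langle R,\mathsf B^{-1}R\rangle$. Now $\sum_{i<n}R(\omega_i)$ equals $\frac1n\sum_{i<n}u(\omega_i)+u(\omega_0)-u(\omega_n)$ plus a martingale of variance at most $2n\langle u,(1-\mathcal P)u\rangle$. Its second moment is thus at most $Cn\langle u,R\rangle$, and \eqref{spec} yields
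\[
\EE\Big(\sum_{i<n}R(\omega_i)\Big)^2\leq Cn\|\psi\|_2^2\Big(1+\frac{\ell+\log N}\nu\Big).
\]
The differences $\int\psi J_i-F_\psi(\omega_i)$ are martingale increments of variance at most $C\|\psi\|_2^2$. Taking $n=\tau N$ and $\ell=\delta L$, we obtain
\begin{equation}\label{BG}
\EE\Big(\A_\tau-\tfrac12\rho''(\lambda)\sum_{i<\tau N}\mathcal Q(\omega_i)\Big)^2\leq C\|\varphi'\|_2^2\,\tau\,(\delta+N^{-1/3}).
\end{equation}

\emph{Step 3: the limit.} The sum in \eqref{BG} has second moment at most $C\|\varphi'\|_2^2\tau^2/\delta$. Choosing $\delta=\sqrt\tau$ gives $\EE\A_\tau^2\leq C\|\varphi'\|_2^2\tau^{4/3}$ for $\tau=n/N\leq1$. With \eqref{ito}, this proves the second assertion.

By stationarity and the criteria of Kolmogorov and Mitoma, $(\Y,\A)$ is tight, and in any limit $\A(\varphi)$ has zero quadratic variation. The two martingale decompositions pass to the limit. Finally, for fixed $\delta$, the quantity $\frac12\rho''(\lambda)N\mathcal Q$ differs from $\gamma\int\varphi'(\Y*j_\delta)^2$ by $o(1)$ in $L^2$. So \eqref{BG} gives the third condition of Theorem \ref{GP}, which identifies the limit.
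\end{proof}

\begin{proof}[Proof of Proposition \ref{stat}]
Let $\Y^0$ be the field with $\nu=0$. By Lemma \ref{visc}, the characteristic functionals of $(\Y^0_0,\Y^0_1)$ and $(\Y_0,\Y_1)$ at $(\varphi_0,\varphi_1)$ differ by at most $\sqrt{2\eps}\,\|\varphi_0'\|_1\|\varphi_1\|_\infty$. Let $N\to\infty$ and then $\eps\to0$. By Lemma \ref{weak}, $(\Y_0^0,\Y_1^0)$ has a limit law depending only on $\gamma$. Both marginals are Poisson, so the rescaled increments of $A$ and $A_N$ converge jointly and locally uniformly.

It remains to recover the additive constant. The process
\[
h(x)=(\lambda L)^{-1/2}\big(A_N(\kappa N+Lx)-A(Lx)-(\lambda\kappa-\rho(\lambda))N\big)
\]
is stationary, ergodic and centred. For $1\leq R\leq R'$, let $\varphi\in C_c^\infty$ satisfy $\varphi'=j_{R'}-j_R$. Then $\Y_1^0(\varphi)-\Y_0^0(\varphi)=\int(j_R-j_{R'})h$. Apply Lemmas \ref{visc} and \ref{weak}, and let $R'\to\infty$ at fixed $N$. This gives
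\[
\big|1-\EE\,e^{i\theta\int j_Rh}\big|\leq\theta^2\big(3\sqrt\eps+C_\eps/R\big),\qquad\theta\in\R .
\]
So $\int j_Rh\to0$ in probability as $R\to\infty$, uniformly in $N$. Since $h(0)-\int j_Rh$ is a continuous function of the increments, $h(0)$ converges jointly with them, to a limit depending only on $\gamma$.

With $L=N^{2/3}$ we get the first statement. For the second, apply the above at the rate $\lambda+m\sigma/L$, with $L$ from \eqref{scales}, so that $\gamma=2^{-3/2}$. By Taylor expansion, using this rate instead of $\lambda$ in the centring shifts $x$ by $m/2+o(1)$, and $\EE\hat A_N(x)=mx-m^2/4+o(1)$. None of these constants depends on $g$ or $\lambda$.
\end{proof}

\subsection{Rarefaction fans}

In this subsection $\lambda\in(0,1)$, $\kappa>0$, $\bar\mu\geq\lambda$ and $c>0$ are such that
\begin{equation}\label{Q}
\rho(z)\geq\rho(\lambda)+\kappa(z-\lambda)+c(z-\lambda)^2\qquad\text{for }0\leq z\leq\bar\mu .
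\end{equation}
Constants are uniform when these parameters stay in compact sets.

Consider a Poisson input with a nondecreasing intensity $\mu(s)\in[0,\bar\mu]$ which vanishes near $-\infty$. Fix $t$ and $W\geq1$, and write $\eta_n=\eta_n(t)$. Define
\[
u_n=\EE\big[\mu(S_n(t))\mid\eta_1,\dots,\eta_{n-1}\big]-\lambda,\qquad\Psi(u)=\int_0^u\!\dd v\int_v^\infty\frac{\dd v'}{v'^2+1/W}.
\]
By Lemma \ref{palm}, $\EE g(\eta_n)=\lambda+\EE u_n$. The function $\Psi$ is increasing and concave, and $|\Psi(u)|\leq\pi\sqrt W|u|$. The next lemma transfers \eqref{Q} to the system out of equilibrium. It rests on the fact that $(u_n)$ is a supermartingale.

\begin{lem}\label{static}
For all $n\geq1$,
\[
\EE\eta_n\geq\rho(\lambda)+\kappa\,\EE u_n+\frac c2\,\EE u_n^2-\frac CW-C\big(\EE\Psi(u_n)-\EE\Psi(u_{n+1})\big).
\]
\end{lem}

\begin{proof}
Write $\EE'$ for the expectation given $\eta_1,\dots,\eta_{n-1}$, and set
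\[
\Delta=\EE[\mu(S_n(t))\mid\eta_1,\dots,\eta_n]-\lambda-u_n,\qquad r=(u_n^2+1/W)^{1/2},\qquad\Theta=\min(\Delta^2/r^2,|\Delta|/r).
\]
Then $r$ is bounded and $\EE'\Delta=0$. Since $S_{n+1}(t)\leq S_n(t)$, we have $u_{n+1}\leq u_n+\Delta$. On $[u_n-r,u_n+r]$ we have $-\Psi''\geq1/(5r^2)$. Hence $\Psi(u_{n+1})\leq\Psi(u_n)+\Psi'(u_n)\Delta-\Theta/10$, and
\begin{equation}\label{bell}
\EE\Theta\leq10\big(\EE\Psi(u_n)-\EE\Psi(u_{n+1})\big).
\end{equation}

Let $z_*=\bar\mu$ if $\bar\mu<1$. Otherwise choose $z_*<1$ such that $\rho(z_*)$ exceeds the right-hand side of \eqref{Q} on all of $[0,\bar\mu]$. With $z=\min(\lambda+u_n,z_*)$, we have $\rho(z)\geq\rho(\lambda)+\kappa u_n+cu_n^2$.

For a small constant $\delta$, put $\bar\jmath=\min(j,\delta^{-1/2}/r)$ and $f(j)=\bar\jmath-\delta r^2\bar\jmath^{\,2}$. This function is nondecreasing. The third moment of $\pi_z$ is bounded, so $\pi_z(f)\geq\rho(z)-C\delta r^2$. The function
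\[
b(j)=\sum_{i>j}\frac{z^{i-j-1}\,(f(i)-\pi_z(f))}{g(j+1)\cdots g(i)}
\]
solves the Stein equation $g(j)b(j-1)-zb(j)=f(j)-\pi_z(f)$. It is nonnegative because $f$ is nondecreasing, and $b(j)\leq C(1+\bar\jmath)$ because $z\leq z_*<1$. By Lemma \ref{palm},
\[
\EE'f(\eta_n)-\pi_z(f)=\EE'\big[(\lambda+u_n+\Delta-z)\,b(\eta_n)\big]\geq-\EE'\big[|\Delta|\,b(\eta_n)\big].
\]
Moreover $|\Delta|\,b(j)\leq\delta r^2(1+\bar\jmath^{\,2})+C_\delta\Theta$. This follows from Young's inequality if $|\Delta|\leq r$, and from $\bar\jmath\leq\delta^{-1/2}/r$ otherwise. The terms in $\bar\jmath^{\,2}$ cancel, leaving
\[
\EE'\eta_n\geq\rho(z)-C\delta r^2-C_\delta\,\EE'\Theta .
\]
Choose $\delta$ with $C\delta\leq c/2$, take expectations and use \eqref{bell}.
\end{proof}

\begin{prop}\label{fan}
Assume \eqref{Q}. Let $B$ be a Poisson input of rate $\lambda$. Let $A$ agree with $B$ on $[-w,w]$ and have no arrival before $-w$. After $w$, let it have the arrivals of $B$ and independent additional ones at rate $\bar\mu-\lambda$. Then $d_n(t)=A_n(t)-B_n(t)$ is nonnegative, and:
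\begin{enumerate}
\item if $2\kappa\leq w\leq\kappa N$, then $\EE d_N(\kappa N)\leq CN/w$;
\item if $w=0$ and $|t-\kappa N|\leq MN^{2/3}$, then $\EE d_N(t)\leq C_MN^{1/3}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $G$ be the distribution function with density proportional to $(1-v^2)_+^4$. For a width $W=W(t)\geq1$ with $0\leq\dot W\leq1/(2\kappa)$, set
\[
\Gamma_n(t)=G\Big(\frac{n-t/\kappa}{W}\Big),\qquad\chi_n=\Gamma_{n+1}-\Gamma_n,\qquad\vartheta_n=-\partial_t\Gamma_n\geq0,\qquad\mathcal D(t)=\sum_{n\geq0}\chi_n\,\EE d_n(t).
\]
In the first case we take $W=w/(2\kappa)$ and start at $t=-w$, when $\mathcal D=0$. The weights at $n=0,1$ vanish for $t>w$. For $|t|\leq w$ we have $d_0=0$ and $u_1\leq0$. In the second case we take $W=M't^{2/3}$, and start at a fixed time after which the weights at $n=0,1$ vanish.

We have $\partial_t\EE d_n=\EE u_n$ and $\EE d_{n-1}-\EE d_n=\EE\eta_n-\rho(\lambda)$. Summation by parts gives
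\[
\mathcal D'=\sum_{n\geq1}\big(\chi_n\EE u_n-\vartheta_n(\EE\eta_n-\rho(\lambda))\big).
\]
Insert Lemma \ref{static} and sum by parts again. The boundary term $\vartheta_1\EE\Psi(u_1)$ is nonpositive. With $e_n=\EE u_n^2$, we find
\[
\mathcal D'\leq\frac CW+\sum_{n\geq1}\Big(\big(|\chi_n-\kappa\vartheta_n|+C\sqrt W\,|\vartheta_n-\vartheta_{n-1}|\big)\sqrt{e_n}-\frac c2\vartheta_ne_n\Big).
\]
Only $O(W)$ terms are nonzero. Taylor's formula and $|G''|\leq C\sqrt{G'}$ give
\[
|\chi_n-\kappa\vartheta_n|+\sqrt W\,|\vartheta_n-\vartheta_{n-1}|\leq C\big(W^{-1}+\dot WW^{-1/2}\big)\sqrt{\vartheta_n}+CW^{-5/2}.
\]
By Young's inequality, $\mathcal D'\leq C(W^{-1}+\dot W^2)$. Hence $\mathcal D(\kappa N)\leq CN/w$ in the first case, and $\mathcal D(t)\leq C_{M'}t^{1/3}$ in the second.

Finally, pass from $B$ to $A$ by first adding the late arrivals and then removing the early ones. By (M1) and (M2), this writes $d_n$ as a sum of two nonnegative terms, one nonincreasing and one nondecreasing in $n$. If $M'$ is large, then in both cases $\chi$ has mass bounded below on each side of $N$. So $\EE d_N\leq C\mathcal D$.
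\end{proof}

\begin{lem}\label{tight}
Assume \eqref{Q} with $\kappa=\rho'(\lambda)$ and $\rho''(\lambda)>0$. Let $A$ vanish on $(-\infty,0]$ and be Poisson of rate $\bar\mu$ afterwards. Then the sequence $\hat A_N$ is tight.
\end{lem}

\begin{proof}
Propositions \ref{stat} and \ref{fan} show that $\hat A_N(0)$ is bounded in probability. By Lemma \ref{palm}, the intensity of $A_N$ in its own filtration $(\mathcal G_t)$ is $\lambda+v_t$, where $v_t=\EE[\mu(S_N(t))\mid\mathcal G_t]-\lambda$. Since $S_N(t)$ is nondecreasing, $v$ is a bounded submartingale.

Let $I(t)=A_N(t+L)-A_N(t)-\lambda L$. By Proposition \ref{fan} and (B), $\EE|I(t)|=O(\sigma)$ for $t=\kappa N+O(L)$. The submartingale property gives $\EE(v_t)_+\leq\EE|I(t)|/L$ and $\EE v_t\geq-\EE|I(t-L)|/L$. By Doob's inequalities, $\sup_{|t-\kappa N|\leq ML}|v_t|=O(\sigma/L)$ in probability. So the drift of $\hat A_N$ is locally Lipschitz, with a constant bounded in probability. Its martingale part has jumps $1/\sigma$ and a bracket with bounded derivative, and is therefore tight as well.
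\end{proof}

\subsection{Comparison with TASEP}

We now assume the conditions on $\kappa$ in one of the first two cases of Theorem \ref{main}. Then $\kappa=\rho'(\lambda)$, and \eqref{Q} holds for some $\bar\mu>\alpha$ (with $\bar\mu=2$ if $\alpha=1$). It remains true, with a uniform $c$, when $(\lambda,\kappa)$ is replaced by $(\lambda',\rho'(\lambda'))$ for $\lambda'$ near $\lambda$.

For counting processes $\Pi_1,\dots,\Pi_n$, define
\[
\Lambda[\Pi_1,\dots,\Pi_n](s,t)=\min_{s=s_0\leq\dots\leq s_n=t}\ \sum_{i=1}^n\big(\Pi_i(s_i)-\Pi_i(s_{i-1})\big).
\]
For TASEP, with $\Lambda$ built from the first $N$ clocks, $A_N(t)=\inf_{s\leq t}(A(s)+\Lambda(s,t))$. We rescale this identity at $\lambda=1/2$. For each $y$ it reads, jointly in law with the input,
\begin{equation}\label{var}
\hat A_N(y)=\inf_x\big(\hat A(x)+\LL_N(y-x)\big),
\end{equation}
where the process $\LL_N$ is independent of the input. By time reversal, $\LL_N$ has the law of the rescaled output of $N-1$ queues fed at rate one from time $0$. It is tight by Lemma \ref{tight}. Applying \eqref{var} to inputs of slope $\pm(m+1)$ and using Proposition \ref{stat}, we see that
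\begin{equation}\label{growth}
\inf_x\big(\LL_N(x)-m|x|\big)\text{ is bounded in probability, for every }m .
\end{equation}

Call an input \emph{tame} if it is obtained from a Poisson input of some slope by changing the slope on finitely many bounded intervals of $x$, adding a constant to $\hat A$, and conditioning $\hat A$ to stay within some $\delta$ of a continuous function on a bounded interval. Up to the constant, its density with respect to the Poisson law is bounded in $L^2$ and converges jointly with $\hat A$. By Proposition \ref{stat}, for a tame input, $(\hat A,\hat A_N)$ has the same limit law as for TASEP.

We write $U_N(y)\preceq V_N(y)$ if
\[
\limsup_{N\to\infty}\ \sup_{|y|\leq M}\big(\EE f(U_N(y))-\EE f(V_N(y))\big)\leq0
\]
for every $M$ and every bounded nondecreasing Lipschitz function $f$. In the proofs, an event is \emph{likely} if its probability for large $N$ can be made arbitrarily close to one by choosing the parameters in the stated order.

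\begin{prop}\label{lower}
Let $h$ be continuous on $\R$, with $h(x)\geq-C(1+|x|)$. Consider inputs which vanish on $(-\infty,0]$, such that $\hat A(x)\geq-C(1+x)$ for $x\geq0$ and $\hat A\geq h-o(1)$ uniformly on compact subsets of $[0,\infty)$. Then $\inf_x(h(x)+\LL_N(y-x))\preceq\hat A_N(y)$.
\end{prop}

\begin{proof}
Take $\delta$ small, then $m$ large, then $R$ large. Lower $h$ on $[R-1,R]$ to a continuous function $\tilde h\geq-C(1+|x|)$ with $\tilde h(R)=-C(1+R)$. Let $B$ be the tame input of slope $-m$ conditioned to stay within $\delta$ of $\tilde h$ on $[-R,R]$.

It is likely that $\hat B\leq\hat A+2\delta$ on $[0,\infty)$. The same then holds on $(-\infty,0]$, where $A$ is constant and $B$ is nondecreasing. By (M1), $\hat A_N\geq\hat B_N-2\delta$. The law of $\hat B_N(y)$ is asymptotically that of $\inf_x(\hat B(x)+\LL_N(y-x))$. It is likely that $\hat B(x)\geq-(C+m+1)(1+|x|)$ for all $|x|\geq R-1$. By \eqref{growth}, it is then likely that the infimum is attained in $[-R+1,R-1]$, where $\hat B\geq h-\delta$.
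\end{proof}

\begin{prop}\label{upper}
Consider inputs whose arrivals are contained in a Poisson process of rate $\alpha$. Let $x_1<\dots<x_p$ be such that the $\hat A(x_i)$ are bounded in probability, and let $n/N\to\eps$. Then
\[
\hat A_{n+N}(y)\preceq\min_i\big(\hat A(x_i)+\LL_N(y-x_i)\big),
\]
up to an error in the definition of $\preceq$ which tends to zero with $\eps$.
\end{prop}

\begin{proof}
We choose the parameters in this order: $R$ large, $\delta$ small, $\eps$ small, $m$ large, $R'$ large. Conditioning on the input, we may assume that $\hat A(x_i)\to c_i$. Let $h(x)=\min_i(c_i+m|x-x_i|)$. For large $m$, $h(x_i)=c_i$.

\emph{Step 1: the first $n$ queues.} Let $\Pi^i$ be a Poisson input started from $0$ at time $Lx_i$, with a rate in $(\alpha,\bar\mu)$. Then $A\leq A(Lx_i)+\Pi^i+O(1)$, so $A_n\leq A(Lx_i)+\Pi^i_n+O(1)$. By Lemma \ref{tight} applied to $n$ queues, the rescaled process $\Pi_n^i$ is tight, and is $O(\eps^{1/3})$ in probability at $x_i$. It is thus likely that $\hat A_n\leq h+\delta$ on $[x_1-2R,x_p+2R]$. By Lemma \ref{palm}, the intensity of $\Pi_n^i$ is at most the rate of $\Pi^i$.

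\emph{Step 2: a dominating input.} Let $H$ be the tame input which stays within $\delta$ of $h$ on $[x_1,x_p]$, has slope $-2m$ on $[x_1-R',x_1]$, slope $2m$ on $[x_p,x_p+R']$, and slope $0$ elsewhere. Obtain $H^*$ from $H$ by deleting the arrivals before $x_1-2R$ and raising the rate to $\bar\mu$ after $x_p+2R$. By Step 1, it is likely that $\hat A_n\leq\hat H^*+O(\delta)$ on all of $\R$. Feeding $H^*$ to the last $N$ queues, we get
\[
\hat A_{n+N}(y)\leq\hat H^*_N(y)+O(\delta).
\]

\emph{Step 3: $H^*$ and $H$ have almost the same output.} Let $B$ be the Poisson input of slope $2m$ which agrees with $H$ on $[x_p,x_p+R']$. Let $y_+=x_p+R+m+o(1)$ be the end of its characteristic from $x_p+R$. We centre the outputs of $H$, $H^*$ and $B$ at $y_+$ by subtracting $\hat H(x_p+R)+m^2$, and call the results $\zeta$, $\zeta^*$ and $\zeta^B$. By Proposition \ref{stat}, the limit law of $\zeta^B$ does not depend on any of the parameters.

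Apply the first part of Proposition \ref{fan} to $B$ on $[x_p,x_p+2R]$, with $w=RL$. The input $A$ of that proposition dominates $H^*$. Hence
\[
\zeta\leq\zeta^*,\qquad\EE(\zeta^*-\zeta^B)_+\leq C/R .
\]
In the other direction, it is likely that $\hat H\geq\min(\hat B,\hat B')-O(\delta)$ on $\R$, where $B'$ is the Poisson input of slope $0$ which agrees with $H$ after $x_p+R'$. As $R'\to\infty$, the output $\hat B'_N(y_+)$ tends to $+\infty$. For TASEP, \eqref{var} then shows that $\zeta\geq\zeta^B-O(\delta)$ is likely. The limit law of $\zeta$ does not depend on $g$, because $H$ is tame. So for every $g$, $\limsup_N\EE[\arctan\zeta^*-\arctan\zeta]$ can be made arbitrarily small. This means that $\hat H_N^*(y_+)-\hat H_N(y_+)$ is small in probability. The same argument applies at $y_-=x_1-R-m+o(1)$.

By (M1) and (M2), $\hat H_N^*-\hat H_N$ is the sum of a nonnegative nondecreasing function and a nonnegative nonincreasing one. On $[y_-,y_+]$ it is bounded by the sum of its values at $y_\pm$, and so it is small.

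Finally, the law of $\hat H_N(y)$ is asymptotically that of $\inf_x(\hat H(x)+\LL_N(y-x))$, which is at most $\min_i(c_i+\LL_N(y-x_i))+\delta$.
\end{proof}

\subsection{Case $\lambda<\alpha$, Tracy--Widom fluctuations}

From now on $A$ is the input \eqref{trueinput}. Replacing $N-n_0$ by $N$ shifts $y$ by $o(1)$. Our estimates are locally uniform in $y$, so it suffices to study $\hat A_N(y)$ in place of $y^2-\xi_N$.

For $i\leq n_0$, let $\Pi_i$ be the clock of particle $i$, of rate $a_i$. For $r\geq1$, let $\Pi_i^r$ count its rings with mark at most $g(r)$. Let $\Lambda^+(t)$ be the value $\Lambda(0,t)$ for the clocks $\Pi_i$ with $a_i=\alpha$, and let $\Lambda^r(t)=\Lambda[\Pi^r_1,\dots,\Pi^r_{n_0}](0,t)$. Both are set to $0$ for $t\leq0$.

\begin{lem}\label{first}
For $t\geq0$, we have $\Lambda^r(t)-n_0r\leq A(t)\leq\Lambda^+(t)$, and
\begin{equation}\label{lin}
\Lambda^r(t)\geq\alpha g(r)t-2\sum_{i\leq n_0}\sup_{s\leq t}|\Pi_i^r(s)-a_ig(r)s| .
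\end{equation}
The arrivals of $\Lambda^+$ are contained in a Poisson process of rate $\alpha$.
\end{lem}

\begin{proof}
Let $N_i=X_i+i$, so that $N_1=\Pi_1$. For $i\geq2$ and all $s\leq t$, we have $N_i(t)\leq N_{i-1}(s)+\Pi_i(t)-\Pi_i(s)$. If $s$ is the last time before $t$ at which the gap in front of particle $i$ is less than $r$, then $N_i(t)\geq N_{i-1}(s)-r+\Pi_i^r(t)-\Pi_i^r(s)$. Iterating gives the two bounds on $A$, since omitting a clock can only increase $\Lambda$. The last two claims follow from the definition of $\Lambda$.
\end{proof}

Suppose $\lambda<\alpha$, and fix $r$ with $\alpha g(r)>\lambda$. By Lemma \ref{first}, $\hat A(x)\geq mx-o(1)$ on $[0,\infty)$ in probability, for every $m$. Apply Proposition \ref{lower} with $h(x)=m|x|$, and let $m\to\infty$ using \eqref{growth} and the tightness of $\LL_N$. Apply Proposition \ref{upper} to $\Lambda^+$ with the single point $x_1=0$. With $V_N(y)=\LL_N(y)$, we obtain
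\begin{equation}\label{chain}
\hat A_{n+N}(y)\preceq V_N(y)\preceq\hat A_N(y),
\end{equation}
where $n/N\to\eps$ and the first relation holds up to an error which vanishes with $\eps$.

The middle term does not depend on the model. To identify it, apply \eqref{chain} with $n=\lfloor\eps N\rfloor$ to a $q$-TASEP with one slow particle in the subcritical phase. By \cite{Bar} (see Remark \ref{qcase}), the right-hand side converges in law to $y^2-\xi$ with $\xi\sim F_{\rm GUE}$. So does the left-hand side when $N\to\infty$ and then $\eps\to0$. Hence $V_N(y)$ converges in law to $y^2-\xi$, and by tightness this holds locally uniformly in $y$.

Now read \eqref{chain} for a general $g$. The second relation gives one half of the claimed convergence. For the other half, write a large integer as $N'=n+N$ with $N=\lfloor N'/(1+\eps)\rfloor$. In the scales of $N'$, the output at $y$ is $(N/N')^{1/3}\hat A_{n+N}((N'/N)^{2/3}y)$. Use the first relation and let $\eps\to0$. This proves the first case of Theorem \ref{main}.

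\subsection{Case $\lambda=\alpha$ and $\kappa=\rho'(\alpha)$, critical value}

Let $b_1,\dots,b_k$ be independent standard Brownian motions, and let $\mathfrak m(x)=\Lambda[b_1,\dots,b_k](0,x)$. By \eqref{tail}, there are integers $r=r(T)=o(\sqrt T)$ such that $T(1-g(r))=o(\sqrt T)$ as $T\to\infty$. On a time interval of order $T$, a minimizing path for $\Lambda^r$ spends a time $o(T)$ on the clocks with $a_i>\alpha$. By Donsker's theorem, the two bounds in Lemma \ref{first} have the same diffusive limit. Therefore, locally uniformly on $[0,\infty)$,
\begin{equation}\label{donsker}
\frac{A(Tx)-\alpha Tx}{\sqrt{\alpha T}}\Longrightarrow\mathfrak m(x),\qquad\frac{\Lambda^+(Tx)-A(Tx)}{\sqrt T}\longrightarrow0 .
\end{equation}

Take $T=L$. Then $\hat A$ converges to $\sqrt2\,\mathfrak m$. By \eqref{lin}, $\hat A(x)\geq-C(1+x)$ on $[0,\infty)$, with a random $C$ which is bounded in probability. By Skorokhod's representation, we may assume that the convergence is almost sure and condition on the input. Set
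\[
V_N(y)=\inf_{x\geq0}\big(\sqrt2\,\mathfrak m(x)+\LL_N(y-x)\big).
\]
Apply Proposition \ref{lower} with $h=\sqrt2\,\mathfrak m$ on $[0,\infty)$ and $h(x)=m|x|$ for $x<0$, and let $m\to\infty$. Apply Proposition \ref{upper} to $\Lambda^+$, with the points $x_i$ forming a fine grid of a long interval $[0,R]$. By \eqref{growth} and the tightness of $\LL_N$, both bounds approximate $V_N(y)$. Thus \eqref{chain} holds with this $V_N$, which depends on the model only through $k$.

We conclude as in the previous subsection, with a critical $q$-TASEP having $k$ slow particles as the reference. By \cite{Bar} and the continuity of $F_{k,y}$ in $y$, the limit of $V_N(y)$ is $y^2-\xi$ with $\xi\sim F_{k,y}$. This proves the second case.

\subsection{Case $\lambda=\alpha$ and $\kappa>\rho'(\alpha)$, Gaussian fluctuations}

Here $\rho''(\alpha)$ may have any sign. Since $\alpha$ is the unique maximizer and $\rho'(\alpha)<\kappa$, condition \eqref{Q} holds with $\lambda=\bar\mu=\alpha$ and the given $\kappa$. Let $\Pi$ be a Poisson input of rate $\alpha$ started at time $0$, and set $t_*=t-\rho'(\alpha)N$. By the second part of Proposition \ref{fan}, $\Pi_N(t)$ is within $O(N^{1/3})$ of the stationary output. The first part of Proposition \ref{stat}, applied from time $t_*$, then gives
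\begin{equation}\label{transport}
\Pi_N(t)=\Pi(t_*)+(\alpha\rho'(\alpha)-\rho(\alpha))N+O(N^{1/3})\quad\text{in probability}.
\end{equation}

Fix a continuous function $h$ with $h(0)=0$, and $\delta>0$. The event that $(\Pi(Nx)-\alpha Nx)/\sqrt N$ stays within $\delta$ of $h$ on $[0,\kappa+1]$ has probability bounded below. Conditionally on it, \eqref{transport} still holds. The output at time $t$ depends only on the input up to time $t$. So by (M1), formula \eqref{transport} holds with an error $o(\sqrt N)$ for any inputs started at time $0$ whose diffusive rescalings converge to $h$. By \eqref{donsker} with $T=N$, this applies to $A$, and
\[
X_N(t)+N=\alpha t-\rho(\alpha)N+\big(A(t_*)-\alpha t_*\big)+o(\sqrt N)\quad\text{in probability}.
\]
Now $t_*\sim(\kappa-\rho'(\alpha))N$, and $-\mathfrak m(1)$ has distribution $G_k$ \cite{Bary,GTW}. The third case follows, and Theorem \ref{main} is proved.

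\begin{rem}\label{sharp}
Take $g(j)=j/(j+1)$, $a_1=a_2=\alpha<1$, and all other speeds equal to $1$. The first gap is a birth and death chain, which converges diffusively to a two-dimensional Bessel process \cite{Lam}. The input $X_2+2$ is therefore diffusively tight, and the last display remains valid along subsequences. Every limit point of the normalized variable in the third case then has mean $\sqrt\pi$, whereas $G_2$ has mean $2/\sqrt\pi$. So the theorem fails if \eqref{tail} is replaced by $1-g(j)=O(1/j)$.
\end{rem}

\begin{thebibliography}{99}\small
\bibitem{AB} A.~Aggarwal and A.~Borodin. Phase transitions in the ASEP and stochastic six-vertex model. \emph{Ann. Probab.} 47 (2019).
\bibitem{ACH} A.~Aggarwal, I.~Corwin and M.~Hegde. KPZ fixed point convergence of the ASEP and stochastic six-vertex models. Preprint, 2024.
\bibitem{Baik} J.~Baik. Painlev\'e formulas of the limiting distributions for nonnull complex sample covariance matrices. \emph{Duke Math. J.} 133 (2006).
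\bibitem{BBP} J.~Baik, G.~Ben Arous and S.~P\'ech\'e. Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices. \emph{Ann. Probab.} 33 (2005).
\bibitem{BKS} M.~Bal\'azs, J.~Komj\'athy and T.~Sepp\"al\"ainen. Microscopic concavity and fluctuation bounds in a class of deposition processes. \emph{Ann. Inst. H. Poincar\'e Probab. Stat.} 48 (2012).
\bibitem{Bar} G.~Barraquand. A phase transition for $q$-TASEP with a few slower particles. \emph{Stochastic Process. Appl.} 125 (2015). arXiv:1404.7409.
\bibitem{Bary} Yu.~Baryshnikov. GUEs and queues. \emph{Probab. Theory Related Fields} 119 (2001).
\bibitem{BC} A.~Borodin and I.~Corwin. Macdonald processes. \emph{Probab. Theory Related Fields} 158 (2014).
\bibitem{FK} P.~A. Ferrari and C.~Kipnis. Second class particles in the rarefaction fan. \emph{Ann. Inst. H. Poincar\'e Probab. Stat.} 31 (1995).
\bibitem{FV} P.~L. Ferrari and B.~Vet\H o. Tracy--Widom asymptotics for $q$-TASEP. \emph{Ann. Inst. H. Poincar\'e Probab. Stat.} 51 (2015).
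\bibitem{GJ} P.~Gon\c calves and M.~Jara. Nonlinear fluctuations of weakly asymmetric interacting particle systems. \emph{Arch. Ration. Mech. Anal.} 212 (2014).
\bibitem{GTW} J.~Gravner, C.~A. Tracy and H.~Widom. Limit theorems for height fluctuations in a class of discrete space and time growth models. \emph{J. Stat. Phys.} 102 (2001).
\bibitem{GP} M.~Gubinelli and N.~Perkowski. Energy solutions of KPZ are unique. \emph{J. Amer. Math. Soc.} 31 (2018).
\bibitem{Joh} K.~Johansson. Shape fluctuations and random matrices. \emph{Comm. Math. Phys.} 209 (2000).
\bibitem{Kel} F.~P. Kelly. \emph{Reversibility and Stochastic Networks}. Wiley, 1979.
\bibitem{KLO} T.~Komorowski, C.~Landim and S.~Olla. \emph{Fluctuations in Markov Processes}. Springer, 2012.
\bibitem{Gen} KPZ and Edwards--Wilkinson scale fluctuation bounds for a generalized class of lattice growth models. arXiv:2612.24334, 2026.
\bibitem{Lam} J.~Lamperti. A new class of probability limit theorems. \emph{J. Math. Mech.} 11 (1962).
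\bibitem{LNS} B.~Landon, C.~Noack and P.~Sosoe. KPZ-type fluctuation exponents for interacting diffusions in equilibrium. \emph{Ann. Probab.} 51 (2023).
\bibitem{LP} G.~Last and M.~Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2018.
\bibitem{QS} J.~Quastel and S.~Sarkar. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. \emph{J. Amer. Math. Soc.} 36 (2023).
\bibitem{Rez} F.~Rezakhanlou. Hydrodynamic limit for attractive particle systems on $\Z^d$. \emph{Comm. Math. Phys.} 140 (1991).
\bibitem{Vet} B.~Vet\H o. Asymptotic fluctuations of geometric $q$-TASEP, geometric $q$-PushTASEP and $q$-PushASEP. \emph{Stochastic Process. Appl.} 148 (2022).
\end{thebibliography}

\end{document}
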